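# The optimal Gevrey smoothing of the non-cutoff Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Gevrey regularity produced by the three-dimensional non-cutoff Boltzmann equation, for large data and for all inverse-power-law interactions. For hard potentials, every weak solution of the homogeneous equation with finite mass, energy and entropy instantly enters the Gevrey class of index $\max\{1,1/(2s)\}$. This proves the Gevrey smoothing conjecture for all hard inverse-power laws. For soft potentials the conjecture is false, even for Gaussian tails, and we find the correct index as a function of the tail. A new threshold appears: finiteness of all polynomial moments guarantees Gevrey smoothing if and only if $\gamma+s\ge0$. The estimates also hold for the inhomogeneous equation, where they upgrade the conditional $C^\infty$ theorem of Imbert and Silvestre to Gevrey or analytic regularity.

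## 1. Introduction

We consider
$$\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad x\in\mathbb T^3,\ v\in\mathbb R^3, \tag{1.1}$$
where
$$\langle Q(g,h),\varphi\rangle=\iiint B\,g_*\,h\,(\varphi'-\varphi)\,d\sigma\,dv_*\,dv,\qquad v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma .$$
Here $g_*=g(v_*)$, $\varphi'=\varphi(v')$ and $B=|v-v_*|^\gamma b(\cos\theta)$, where $\theta$ is the angle between $\sigma$ and $v-v_*$. As usual, $b\geq0$ is supported in $\theta\le\pi/2$. We assume that $\theta^{2+2s}b(\cos\theta)$ is bounded and has a positive limit at $\theta=0$, and that
$$0<s<1,\qquad \max\{-3,-\tfrac32-2s\}<\gamma\le1. \tag{1.2}$$
This includes every potential $r^{-n}$ with $n>1$, for which $s=1/n$ and $\gamma=1-4/n$. Solutions independent of $x$ are called homogeneous.

We write $u\in G^\kappa$ if $\|\partial^\alpha u\|_{L^2}\le C^{|\alpha|+1}(|\alpha|!)^\kappa$ for all $\alpha$. Equivalently, $e^{\varepsilon\langle D\rangle^{1/\kappa}}u\in L^2$ for some $\varepsilon>0$. The analogy with the fractional heat equation suggests the following conjecture, which goes back to Desvillettes and Wennberg [DW] and is stated in [BHRV1].

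**Gevrey smoothing conjecture.** *Every homogeneous weak solution with datum in $L^1_2\cap L\log L$ belongs to $G^{1/(2s)}$ for $t>0$.*

### Previous results

- Barbaroux, Hundertmark, Ried and Vugalter [BHRV1] proved the conjecture for $\gamma=0$, with extra moments when $s$ is close to $1$. In [BHRV2] they proved its analogue for Debye–Yukawa kernels, again with $\gamma=0$.
- For $\gamma>0$, general weak solutions are known to become $C^\infty$ [AMUXY1]. Gevrey smoothing was obtained under Maxwellian decay by Morimoto and Ukai [MU]. For (1.1), Chen, Li and Xu [CLX] obtained the index $\max\{1,1/(2s)\}$ near equilibrium.
- For $\gamma<0$, He, Ji and Li [HJL] constructed local solutions of (1.1) from large data with Gaussian tails, with Gevrey index $\max\{1,(2-\gamma)/(4s)\}$. They remark that their method extends to $0\le\gamma\le1$, and to tails $e^{-a|v|^\rho}$ with $\rho>\gamma+2s$, where for soft potentials it gives $\max\{1,(\rho-\gamma)/(2s\rho)\}$. They support optimality by a toy model.
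- For $\gamma+2s<0$, He and Ji [HJ] showed that data with finite polynomial decay may gain only finitely many derivatives.
- For large solutions of (1.1) with $0\le\gamma+2s\le2$, Imbert and Silvestre [IS] derived $C^\infty$ estimates from hydrodynamic bounds.

Hard potentials create tails of order $\min\{\gamma/(1-s),2\}$ [F]. This is smaller than $\gamma+2s$ when $\gamma$ is small, so the extension indicated in [HJL] would not settle the conjecture.

### New results

For $0<\rho\le2$, we say that $f$ has a *tail of order $\rho$* if $\sup_t\iint fe^{a|v|^\rho}dx\,dv<\infty$ for some $a>0$. A tail of order $0$ means that all polynomial moments are bounded. Define
$$\kappa_*=\begin{cases}\dfrac1{2s},&\gamma\ge0,\\[2mm] \dfrac{\rho-\gamma}{2s\rho},&\gamma<0,\ \rho\ge\gamma+2s,\\[2mm] \dfrac1{\gamma+2s},&-s\le\gamma<0,\ \rho<\gamma+2s,\\[2mm] \dfrac{\rho-\gamma-s}{s\rho},&\gamma<-s,\ \rho<\gamma+2s.\end{cases}\tag{1.3}$$
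Thus $\kappa_*=\infty$ exactly when $\rho=0$ and $\gamma<-s$.

A *regular solution* is a nonnegative solution $f\in C^1([0,T];\mathcal S(\mathbb T^3\times\mathbb R^3))$ of (1.1) with $\int f\,dv\ge m_0>0$. It always has a tail of order $0$.

**Theorem 1.** *Let $f$ be a regular solution with a tail of order $\rho\in[0,2]$. Suppose $\kappa_*<\infty$ and put $\kappa=\max\{1,\kappa_*\}$. For all $\ell\ge0$ and $0<\tau<T$,*
$$\sup_{\tau\le t\le T}\|\langle v\rangle^\ell\partial_{x,v}^\alpha f(t)\|_{L^\infty}\le C^{|\alpha|+1}(|\alpha|!)^\kappa\qquad(\alpha\in\mathbb N^6).\tag{1.4}$$
*The constant depends only on $B,\rho,\ell,\tau,m_0$, finitely many Schwartz seminorms of $f$ (uniform in time), and the tail bound if $\rho>0$.*

**Theorem 2.** *Let $f$ be a homogeneous weak solution with $0\neq f_0\in L^1_2\cap L\log L$.*

*(a) If $\gamma>0$, then $f(t)\in G^{\max\{1,1/(2s)\}}$ for every $t>0$.*

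*(b) If $\max\{-2s,-1\}<\gamma\le0$, $f_0$ has a tail of order $\rho$, and $\kappa_*<\infty$, then $f(t)\in G^{\max\{1,\kappa_*\}}$ for every $t>0$. For the remaining $\gamma<0$, the same holds for regular homogeneous solutions.*

Global smooth solutions for very soft inverse-power laws are constructed in [ISV].

**Theorem 3.** *For every $\rho\in[0,2]$ and $T>0$ there is a regular homogeneous solution on $[0,T]$ whose datum has a tail of order $\rho$, and such that $f(T)\notin G^\kappa$ for every $\kappa<\kappa_*$.*

So the conjecture holds for $\gamma>0$, $s\le\frac12$, and fails for every $\gamma<0$ in (1.2). For the potentials $r^{-n}$ one always has $\kappa_*>1$, and the optimal indices are as follows.

| | $n\ge4$ | $3\le n<4$ | $1<n<3$ |
|---|---|---|---|
| all moments finite | $n/2$ | $n/(n-2)$ | no Gevrey smoothing |
| Gaussian tail | $n/2$ | $(n+4)/4$ | $(n+4)/4$ |

One question is left open. If $\kappa_*<1$, we prove analyticity but do not decide whether the ultra-analytic index $\kappa_*$ is attained.

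The main theorem of [IS] concerns kernels with $b\approx\theta^{-2-2s}$ and $0\le\gamma+2s\le2$. It applies to smooth, rapidly decaying solutions whose mass density is bounded above and below and whose energy and entropy densities are bounded above. It bounds all Schwartz seminorms for $t\ge\tau$ in terms of $\tau$ and these hydrodynamic bounds. When $\gamma\le0$, the polynomial decay of $f_0$ also enters. Theorem 1 with $\rho=0$ therefore gives:

**Corollary 4.** *In the setting of [IS], let $B$ satisfy our assumptions with $\gamma\ge-s$. Then (1.4) holds with $\kappa=\max\{1,1/(2s+\min\{\gamma,0\})\}$. The constant depends only on $B,\ell,\tau$, the hydrodynamic bounds and, if $\gamma\le0$, the decay of $f_0$.*

### The mechanism

When a particle of speed $R$ hits a slow particle and is deflected by an angle $\theta$, it loses speed of order $R\theta^2$. A radial oscillation of frequency $K$ is therefore damped at the rate
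$$R^\gamma K^{2s}+R^{\gamma+s}K^s .$$
The second term is absent from the usual fractional heat models. Adding the tail exponent $R^\rho$ and minimizing over $R\geq1$ gives $K^{1/\kappa_*}$.

We work with the exact Dirichlet form of the collision operator, which contains this second term. In its norm the upper and lower bounds match with no loss of weight. Dirichlet-form norms come from [AMUXY2, GS], and the splitting of a collision into a rotation and a dilation is due to He [H]. Polynomially weighted estimates related to those of Section 3 appear in [AMSY, CHJ, CG]. The time-dependent vector fields of Section 4 are those of [CLX].

### Quoted results and notation

Weak solutions are those of Villani [V]; see [AMUXY1, Definition 1.1]. In particular they conserve energy and lie in $L^1_{\rm loc}([0,\infty);L^1_{2+\max\{\gamma,0\}})$. We use three known facts.

**(F1)** Homogeneous weak solutions propagate polynomial moments on bounded time intervals. If $\gamma>0$, all moments are bounded on compact subsets of $(0,\infty)$ [W, V, CCL].

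**(F2)** If $\gamma>\max\{-2s,-1\}$ and all moments of a homogeneous weak solution are bounded on $[T_0,T_1]$, then it is bounded in $\mathcal S$ on $[t_0,T_1]$ for each $t_0>T_0$ [AMUXY1, Theorem 1.1].

**(F3)** Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, $\mathcal Lh=Q(\mu,h)+Q(h,\mu)$ and $L=-\mu^{-1/2}\mathcal L\mu^{1/2}$. Then $L$ is symmetric and nonnegative. With $\mathcal D_\mu$ as defined in Section 2, and for $g\in\mathcal S$ [AMUXY2, Section 2],
$$c\|\langle v\rangle^{\gamma/2}g\|_{H^s}^2-C\|g\|^2\le\langle Lg,g\rangle\le C\mathcal D_\mu(g)+C\|\langle v\rangle^{s+\gamma/2}g\|^2 .$$

Throughout, $\|\cdot\|$ is the $L^2(\mathbb R^3)$ norm. We write $[u]_{s,\Omega}$ for the Gagliardo seminorm on $\Omega$, and $\|u\|_{H^s}^2=\|u\|^2+[u]_{s,\mathbb R^3}^2$.

## 2. The Dirichlet form

Put $c_\theta=\cos\frac\theta2$ and $s_\theta=\sin\frac\theta2$. Then
$$v'=c_\theta^2v+s_\theta^2v_*+c_\theta s_\theta|v-v_*|\,n$$
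for a unit vector $n\perp v-v_*$. Let $\operatorname{Av}$ denote the average over $n$, so that $\int bF\,d\sigma=\int\operatorname{Av}F\,d\nu(\theta)$ with $d\nu=2\pi\sin\theta\,b\,d\theta$. The $\theta$-integral is always performed last. The proofs below show that it converges absolutely whenever the norms in our bounds are finite.

The vector $v'-v_*$ has length $c_\theta|v-v_*|$ and makes the angle $\theta/2$ with $v-v_*$. Also $|v'-v|=s_\theta|v-v_*|$. Polar coordinates about $v_*$ and about $v$ give, for fixed $\theta$,
$$\begin{aligned}\int|v-v_*|^\gamma\operatorname{Av}F'\,dv&=c_\theta^{-3-\gamma}\int|v-v_*|^\gamma F\,dv,\\ \int|v-v_*|^\gamma\operatorname{Av}F'\,dv_*&=s_\theta^{-3-\gamma}\int|v-v_*|^\gamma F_*\,dv_*.\end{aligned}\tag{2.1}$$
With $\zeta=|v-v_*|\,n\cdot v$, we have
$$\langle v'\rangle^2=c_\theta^2\langle v\rangle^2+s_\theta^2\langle v_*\rangle^2+2c_\theta s_\theta\zeta,\qquad\operatorname{Av}\zeta=0,\quad|\zeta|\le|v\wedge v_*|.\tag{2.2}$$

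For a fixed collision partner $v_*=a$, define
$$D_a(u)=\iint b\,|u'-u|^2d\sigma\,dv,\qquad |\!|\!|u|\!|\!|^2=\|u\|_{H^s}^2+D_0(u).$$

Write $u(r\omega)=r^{-3/2}\tilde u(\log r,\omega)$. Take the Fourier transform in $\log r$, with dual variable $\tau$, and expand in spherical harmonics of degree $l$. This transformation is unitary. In these variables let $\Lambda$ be the multiplier
$$\Lambda=1+|\tau|^s+l^{2s}.$$
Fix also a smooth dyadic partition $\sum_R\chi_R^2=1$, $R=1,2,4,\dots$. Here $\chi_1$ is supported in $|v|\le2$, and $\chi_R=\chi(\cdot/R)$ is supported in $R/2\le|v|\le2R$ for $R\ge2$.

**Lemma 2.1.**

*(a) For $v_*=0$ and $j\in\mathbb R$, $\ \big|\iint b\,u\,(c_\theta^j\varphi'-\varphi)\big|\lesssim_j\|\Lambda^{1/2}u\|\,\|\Lambda^{1/2}\varphi\|$.*

*(b) $D_0(u)+\|u\|^2\approx\|\Lambda^{1/2}u\|^2$.*

*(c) $|\!|\!|u|\!|\!|\lesssim\|\langle v\rangle u\|_{H^s}$. For $v_*=a$ and $r>0$,*
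$$\int_{|v-a|\le r}\int b\,|u'-u|^2d\sigma\,dv\lesssim r^{2s}[u]_{s,B(a,r)}^2.\tag{2.3}$$

*(d) For $0\le\vartheta\le s$, $\ \sum_RR^\vartheta\,\||D|^{s-\vartheta/2}(\chi_Ru)\|^2\lesssim|\!|\!|u|\!|\!|^2$.*

*Proof.* (a) By the Funk–Hecke formula, $u\mapsto\operatorname{Av}u'$ is the multiplier $c_\theta^{-3/2+i\tau}P_l(c_\theta)$, where $P_l$ is the Legendre polynomial. Since $|P_l|\le1$ and $1-P_l(x)\le l(l+1)(1-x)/2$,
$$|c_\theta^{j-3/2+i\tau}P_l(c_\theta)-1|\lesssim_j\min\{1,\theta^2(1+|\tau|+l^2)\}.$$
The $\nu$-integral of the right side is $O(\Lambda)$.

(b) The form $D_0$ has the multiplier
$$\int\Big[(1-c_\theta^{-3/2})^2+2c_\theta^{-3/2}\big(1-\cos(\tau\log c_\theta)P_l(c_\theta)\big)\Big]d\nu .$$
It is $O(\Lambda)$ as in (a), and the integrand is nonnegative. For large $|\tau|$, the angles with $1\le|\tau\log c_\theta|\le2$ contribute at least $c|\tau|^s$. For large $l$, Bernstein's inequality $|P_l(c_\theta)|^2\le2/(\pi ls_\theta)$ shows that the angles $10/l\le\theta\le20/l$ contribute at least $cl^{2s}$.

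(c) Let $A=(1+\tau^2+l^2)^{1/2}$. Then $\|Au\|\approx\|u\|+\||v|\nabla u\|$ and $A^s\lesssim\Lambda\lesssim A^{2s}$. Multiplication by $\langle v\rangle^{-1}$ maps $L^2$ to $L^2$ and $H^1$ to the domain of $A$. Interpolation and (b) give the first bound.

For (2.3), translate and scale to $a=0$, $r=1$. Subtract the mean of $u$ on the ball, and extend the result to an $H^s$ function supported in $B(0,2)$. By the fractional Poincaré inequality its norm is $O([u]_{s,B(0,1)})$. Since $|v'|\le|v|$, the first bound gives (2.3).

(d) We have $R^\vartheta|\xi|^{2s-\vartheta}\le|\xi|^{2s}+R^s|\xi|^s$, so it suffices to treat $\vartheta=0$ and $\vartheta=s$. Interpolation between $L^2$ and $H^1$ gives $\sum\|\chi_Ru\|_{H^s}^2\lesssim\|u\|_{H^s}^2$. This covers $\vartheta=0$ and the term $R=1$.

Multiplication by a smooth cutoff of an annulus maps the domain of $A$ to $H^1$. By interpolation, functions $U$ supported in $\frac12\le|v|\le2$ satisfy
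$$\|U\|_{H^{s/2}}^2\lesssim\|A^{s/2}U\|^2\lesssim D_0(U)+\|U\|^2 .$$
The form $D_0$ scales like $\|\cdot\|^2$, so for $R\geq2$
$$R^s\||D|^{s/2}(\chi_Ru)\|^2\lesssim D_0(\chi_Ru)+\|\chi_Ru\|^2 .$$
Sum over $R$, using $(\chi_Ru)'-\chi_Ru=\chi_R'(u'-u)+(\chi_R'-\chi_R)u$ and $\sum_R|\chi_R'-\chi_R|^2\lesssim\theta^2$. ∎

A *$\delta$-ball* is a ball of radius $\delta$ contained in $B(0,1/\delta)$.

**Lemma 2.2.** *We have $D_a(u)\lesssim\langle a\rangle^2|\!|\!|u|\!|\!|^2$. For every $\delta$-ball $\mathcal B$,*
$$|\!|\!|u|\!|\!|^2\lesssim_\delta\int_{\mathcal B}D_a(u)\,da+\|u\|^2 .$$

*Proof.* Expand the square and use Bobylev's identity, as in [ADVW]. With $\xi^\pm=(\xi\pm|\xi|\sigma)/2$,
$$D_a(u)=(2\pi)^{-3}\iint b\Big(\frac\xi{|\xi|}\cdot\sigma\Big)\big|\hat u(\xi)-e^{-ia\cdot\xi^-}\hat u(\xi^+)\big|^2d\sigma\,d\xi .$$
Since $|\xi^-|=\tan(\theta/2)|\xi^+|$, the triangle inequality and the change of variables $\xi\mapsto\xi^+$ give
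$$|D_a(u)^{1/2}-D_0(u)^{1/2}|^2\lesssim\iint\min\{1,\theta^2|a|^2|\xi|^2\}|\hat u(\xi)|^2d\nu\,d\xi\lesssim|a|^{2s}\|u\|_{H^s}^2.\tag{2.4}$$
This proves the first claim.

Let $g=1_{\mathcal B}/|\mathcal B|$. The average over $a\in\mathcal B$ of the squared modulus in the formula for $D_a$ is at least
$$(1-|\hat g(\xi^-)|)|\hat u(\xi)|^2\gtrsim_\delta\min\{1,|\xi^-|^2\}|\hat u(\xi)|^2 .$$
Integration bounds $\|u\|_{H^s}^2$ as required. Then (2.4) bounds $D_0(u)$. ∎

We now restore the kinetic factor. For $g\ge0$ set
$$\mathcal D_g(h)=\iiint Bg_*|h'-h|^2,\qquad\mathcal N_g(h)=\iint|v-v_*|^\gamma g_*|h|^2,\qquad\mathcal E_g=\mathcal D_g+\mathcal N_g .$$

**Proposition 2.3.** *There is an absolute constant $\ell_0$ such that the following hold.*

*(a) $\big|\iiint Bg_*h\,(c_\theta^j\varphi'-\varphi)\big|\lesssim_j\mathcal E_{|g|}(h)^{1/2}\mathcal E_{|g|}(\varphi)^{1/2}$ for $j\in\mathbb R$.*

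*(b) $\mathcal E_{|g|}(h)\lesssim\|\langle v\rangle^{\ell_0}g\|\;|\!|\!|\langle v\rangle^{\gamma/2}h|\!|\!|^2$.*

*(c) If $g\ge0$ and $g\ge\delta$ on a $\delta$-ball, then $|\!|\!|\langle v\rangle^{\gamma/2}h|\!|\!|^2\lesssim_\delta\mathcal E_g(h)$ for $h\in\mathcal S$.*

*Proof.* (a) Fix $v_*$ and translate it to $0$. Put $u=|v|^{\gamma/2}h$ and $\psi=|v|^{\gamma/2}\varphi$. The integral in $(v,\sigma)$ equals $\iint b\,u\,(c_\theta^{j-\gamma/2}\psi'-\psi)$. Moreover,
$$u'-u=c_\theta^{\gamma/2}|v|^{\gamma/2}(h'-h)+(c_\theta^{\gamma/2}-1)u,$$
and likewise for $\psi$. Apply Lemma 2.1(a),(b), and then the Cauchy–Schwarz inequality in $v_*$.

(b) Now put $u=\langle v\rangle^{\gamma/2}h$ and $a=v_*$. On the segment $[v,v']$ we have $|z-a|\approx|v-a|$, so $\langle z\rangle/\langle v\rangle$ and its inverse are $O(\langle a\rangle)$. Also $|v'-v|\lesssim\theta\langle a\rangle\langle v\rangle$. The mean value theorem gives $(\langle v'\rangle/\langle v\rangle)^{\pm\gamma/2}=1+O(\theta\langle a\rangle^C)$, with $C$ absolute. Hence
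$$\begin{aligned}\langle v\rangle^\gamma|h'-h|^2&\lesssim\langle a\rangle^C\big(|u'-u|^2+\theta^2|u|^2\big),\\ |u'-u|^2&\lesssim\langle a\rangle^C\big(\langle v\rangle^\gamma|h'-h|^2+\theta^2|u|^2\big).\end{aligned}\tag{2.5}$$
Further, $|v-a|^\gamma\langle v\rangle^{-\gamma}\lesssim\langle a\rangle^3(1+|v-a|^\gamma1_{|v-a|\le1})$. Let $G=\langle v\rangle^{C+3}|g|$. By Lemma 2.2, the term $1$ contributes at most $C\|G\|_{L^1}|\!|\!|u|\!|\!|^2$.

Split the other term into dyadic shells $|v-a|\approx r\le1$. By (2.3), the differences on one shell contribute at most
$$Cr^{\gamma+2s}\int G(a)[u]_{s,B(a,r)}^2\,da\lesssim r^{\gamma+2s+3/2}\|G\|\,\|u\|_{H^s}^2 .$$
By the Hölder, Young and Sobolev inequalities, the terms in $|u|^2$ contribute at most
$$Cr^\gamma\|G*1_{B(0,r)}\|_{L^{3/(2s)}}\|u\|_{L^{6/(3-2s)}}^2\lesssim r^{\gamma+\min\{3,\,3/2+2s\}}\|G\|_{L^1\cap L^2}\|u\|_{H^s}^2 .$$
Both series converge by (1.2).

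(c) Let $\mathcal B$ be the ball and $u=\langle v\rangle^{\gamma/2}h$. Since $\int_{\mathcal B}|v-a|^\gamma da\gtrsim_\delta\langle v\rangle^\gamma$, we have $\|u\|^2\lesssim_\delta\mathcal N_g(h)$. For $a\in\mathcal B$ and $|v-a|>r$ we have $\langle v\rangle^\gamma\le C_{\delta,r}|v-a|^\gamma$. Use (2.5) there, and (2.3) on $|v-a|\le r$. Lemma 2.2 gives
$$|\!|\!|u|\!|\!|^2\le C_{\delta,r}\mathcal E_g(h)+C_\delta r^{2s}\|u\|_{H^s}^2 .$$
Choose $r$ small. ∎

## 3. Weighted estimates without loss

Let $w=\langle v\rangle^\ell$ and define the Hilbert norms
$$\|h\|_X=\|wh\|,\qquad\|h\|_Y=|\!|\!|\langle v\rangle^{\gamma/2}wh|\!|\!| .$$

**Proposition 3.1.** *For every sufficiently large $\ell$, depending only on $B$,*
$$|(Q(g,h),\varphi)_X|\lesssim\big(\|g\|_X\|h\|_Y+\|g\|_Y\|h\|_X\big)\|\varphi\|_Y.\tag{3.1}$$
*If $0\le f\in\mathcal S$ and $f\ge\delta$ on a $\delta$-ball, then for real $h\in\mathcal S$*
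$$(Q(f,h)+Q(h,f),h)_X\le-c\|h\|_Y^2+C\|h\|_X^2.\tag{3.2}$$
*Here $c,C>0$ depend only on $B,\ell,\delta$ and a Schwartz seminorm of $f$.*

*Proof.* Put $H=wh$, $\Phi=w\varphi$ and $P=w'-c_\theta^\ell w$. Then
$$(Q(g,h),\varphi)_X=\iiint Bg_*H(c_\theta^\ell\Phi'-\Phi)+\iiint Bg_*hP\Phi'=:I+J .$$
Proposition 2.3(a) gives $|I|\lesssim\mathcal E_{|g|}(H)^{1/2}\mathcal E_{|g|}(\Phi)^{1/2}$.

Let $y=s_\theta\langle v_*\rangle/\langle v\rangle$, which does not depend on $n$. By (2.2),
$$w'/w=(c_\theta^2+2c_\theta y\eta+y^2)^{\ell/2},\qquad|\eta|\le1,\quad\operatorname{Av}\eta=0 .$$
Split $J=J_1+J_2$ according to whether $y\le1$ or $y>1$. Write $\tilde g=\langle v\rangle^2|g|$ and $\tilde h=\langle v\rangle^2|h|$.

For $y\le1$, Taylor's formula gives $|P|\lesssim yw$ and $|\operatorname{Av}P|\lesssim y^2w$. Writing $\Phi'=(\Phi'-\Phi)+\Phi$, we obtain
$$|J_1|\lesssim\mathcal N_{\tilde g}(H/\langle v\rangle)^{1/2}\,\mathcal E_{\tilde g}(\Phi)^{1/2}.\tag{3.3}$$

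For $y>1$,
$$|P|\le w(1+y)^\ell\le s_\theta^\ell w_*+C_\ell s_\theta^{\ell-1}\langle v\rangle w_*/\langle v_*\rangle .$$
The Cauchy–Schwarz inequality at fixed $\theta$ and the second identity in (2.1) give
$$|J_2|\le\varepsilon_\ell\,\mathcal N_{|h|}(wg)^{1/2}\mathcal N_{|h|}(\Phi)^{1/2}+C_\ell\,\mathcal N_{\tilde h}(wg/\langle v\rangle)^{1/2}\mathcal N_{\tilde h}(\Phi)^{1/2},\tag{3.4}$$
where $\varepsilon_\ell=\int s_\theta^{\ell-(3+\gamma)/2}d\nu\to0$ as $\ell\to\infty$. For $\ell\ge\ell_0+2$, these bounds and Proposition 2.3(b) prove (3.1).

For (3.2), first consider $I$ with $g=f$ and $\varphi=h$. We have
$$H(c_\theta^\ell H'-H)=-\tfrac12c_\theta^\ell(H'-H)^2+\tfrac12c_\theta^\ell H'^2+(\tfrac12c_\theta^\ell-1)H^2 .$$
For $\ell\ge4$, the first identity in (2.1) therefore gives
$$I\le-2^{-1-\ell/2}\mathcal D_f(H)-\lambda_0\mathcal N_f(H),\qquad\lambda_0=\tfrac12\int s_\theta^2\,d\nu .$$
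In $(Q(h,f),h)_X$, the first term of (3.4) is exactly $\varepsilon_\ell\mathcal N_f(H)$. Take $\ell$ so large that $\varepsilon_\ell\le\lambda_0/2$.

Every other term, for either order of the arguments, is $O(\|h\|_X\|h\|_Y)$. This follows from Proposition 2.3(b) and
$$\mathcal N_{\tilde f}(H/\langle v\rangle)\lesssim\|\langle v\rangle^{\gamma/2-1}H\|^2\le\|h\|_X^2 .$$
Proposition 2.3(c) and Young's inequality finish the proof. ∎

From now on $\ell$ is large enough for Proposition 3.1.

**Lemma 3.2.** *Let $0\le\vartheta\le s$, $q=2s-\vartheta$ and $p=\max\{-\gamma-\vartheta,0\}/q$. For every $M\ge1$,*
$$\|\nabla u\|_X^2\lesssim M^{-q}\|\nabla u\|_Y^2+M^2\|\langle v\rangle^pu\|_X^2 .$$

*Proof.* With $W_R=\chi_R\langle v\rangle^{\ell+\gamma/2}$ we have $\|\partial_ju\|_X^2\approx\sum_RR^{-\gamma}\|W_R\partial_ju\|^2$. Split $W_R\partial_ju$ at the frequency $K_R=MR^p$.

Since $R^{-\gamma}K_R^{-q}\le M^{-q}R^\vartheta$, Lemma 2.1(d) bounds the sum of the high-frequency parts by $CM^{-q}\|\partial_ju\|_Y^2$. The low-frequency part has norm at most $K_R\|W_Ru\|+\|(\partial_jW_R)u\|$. Summing gives the second term. ∎

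## 4. Proof of Theorem 1

Choose $\vartheta=0,\,0,\,-\gamma,\,s$ in the four respective cases of (1.3). With $p,q$ as in Lemma 3.2,
$$\kappa_*=\frac1q+\frac p\rho,$$
where $p/\rho$ means $0$ if $p=0$. By working on time windows of length $\min\{\tau,1\}$, we may assume $T\le1$.

**Step 1: norms in $x$.** For a small $\delta_1>0$ put
$$\|h\|_{\mathcal X}^2=\sum_{|\eta|\le2}\delta_1^{2|\eta|}\int_{\mathbb T^3}\|\partial_x^\eta h\|_X^2\,dx,$$
and define $\mathcal Y$ in the same way from $Y$. By the Hilbert-valued embeddings $H^2_x\subset L^\infty_x$ and $H^1_x\subset L^4_x$, estimate (3.1) holds with $\mathcal X,\mathcal Y$ in place of $X,Y$.

The lower bound on the mass and the Schwartz bounds give a fixed $\delta$ such that each $f(t,x,\cdot)$ is at least $\delta$ on some $\delta$-ball. Apply (3.2) to each $\partial_x^\eta h$. By (3.1), the terms in which an $x$-derivative falls on $f$ total at most $C\delta_1(\|h\|_{\mathcal X}+\|h\|_{\mathcal Y})\|h\|_{\mathcal Y}$. We fix $\delta_1$ so small that (3.2) also holds with $\mathcal X,\mathcal Y$.

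**Step 2: vector fields.** Fix an integer $m\ge2+4/q$. For $j=1,2,3$ let
$$\Gamma_j=t^m\partial_{x_j}+mt^{m-1}\partial_{v_j},\qquad\Gamma_{j+3}=t^{m+1}\partial_{x_j}+(m+1)t^m\partial_{v_j}.$$
These fields commute, vanish at $t=0$, and satisfy
$$t^m\partial_{v_j}=\Gamma_{j+3}-t\Gamma_j,\qquad t^{m+1}\partial_{x_j}=(m+1)t\Gamma_j-m\Gamma_{j+3}.\tag{4.1}$$
Each commutator $\Theta_i=[\partial_t+v\cdot\nabla_x,\Gamma_i]$ is a $v$-derivative times a function of $t$ of size $O(t^{m-2})$.

By translation invariance, $Q$ obeys the Leibniz rule. Thus $f_\alpha=\Gamma^\alpha f$, for $|\alpha|=k\ge1$, vanishes at $t=0$ and solves
$$\begin{aligned}(\partial_t+v\cdot\nabla_x)f_\alpha={}&Q(f,f_\alpha)+Q(f_\alpha,f)\\&+\sum_{0<\beta<\alpha}\binom\alpha\beta Q(f_\beta,f_{\alpha-\beta})+\sum_i\alpha_i\Theta_if_{\alpha-e_i}.\end{aligned}\tag{4.2}$$
All constants below are independent of $k$.

**Step 3: trading a weight for a derivative.** We claim that at each time
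$$\max_{|\beta|=k-1}\|k^{1/q}\langle v\rangle^pf_\beta\|_{\mathcal X}\le\max_{|\alpha|=k}\|f_\alpha\|_{\mathcal X}+C^k(k!)^\kappa.\tag{4.3}$$
Put $R=k^{1/\rho}$ and $\omega=k^\kappa(1+|v|^2/R^2)^{p/2}$. If $p=0$, simply put $\omega=k^\kappa$. Then $\omega\ge k$ and $\omega\ge k^{1/q}\langle v\rangle^p$. Let
$$A_j=\max_{|\beta|=j}\|\omega^{k-j}f_\beta\|_{\mathcal X},\qquad0\le j\le k .$$
Since $R^2\ge k$, the weight $W=w^2\omega^{2(k-j)}$ satisfies $|\Gamma_i^2W|\le CkW\le Ck^{-1}\omega^2W$. The identity
$$\iint W(\Gamma_iu)^2=-\iint Wu\,\Gamma_i^2u+\tfrac12\iint(\Gamma_i^2W)u^2$$
therefore gives
$$A_j^2\le A_{j-1}A_{j+1}+Ck^{-1}A_{j-1}^2\qquad(1\le j\le k-1).$$
Suppose $A_{k-1}>A_k$. Then $A_0,\dots,A_{k-1}$ are positive, and the ratios $r_j=A_j/A_{j-1}$ satisfy $r_k<1$ and $r_j^2\le r_jr_{j+1}+C/k$. Hence $r_j^2\le r_{j+1}^2+2C/k$, and all $r_j^2$ are at most $1+2C$. In every case, then, $A_{k-1}\le A_k+C^kA_0$.

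It remains to bound $A_0$. If $p=0$, then $A_0\le Ck^{\kappa k}$. If $p>0$, let $a$ be the tail constant. The inequality $(1+y^2)^{p/2}\le Ce^{ay^\rho/2}$ gives $\omega^k\le C^kk^{\kappa k}e^{a|v|^\rho/2}$. Integration by parts in $x$ gives
$$\iint w^2e^{a|v|^\rho}|\partial_x^\eta f|^2\le\|w^2\partial_x^{2\eta}f\|_{L^\infty}\iint fe^{a|v|^\rho}\le C .$$
So $A_0\le C^kk^{\kappa k}$. Since $k^k\le e^kk!$, this proves (4.3).

**Step 4: the commutator.** Let $u=f_{\alpha-e_i}$. Then
$$|(\alpha_i\Theta_iu,f_\alpha)_{\mathcal X}|\lesssim k\|f_\alpha\|_{\mathcal X}^2+kt^{2m-4}\|\nabla_vu\|_{\mathcal X}^2 .$$
Apply Lemma 3.2 with $M=(k/(\varepsilon t^4))^{1/q}$, where $0<\varepsilon<1$. Since $2m-4-8/q\ge0$,
$$kt^{2m-4}\|\nabla_vu\|_{\mathcal X}^2\le C\varepsilon\|t^m\nabla_vu\|_{\mathcal Y}^2+C_\varepsilon k\,\|k^{1/q}\langle v\rangle^pu\|_{\mathcal X}^2 .$$
By (4.1), the first term is at most $C\varepsilon\sum_{j=1}^6\|f_{\alpha-e_i+e_j}\|_{\mathcal Y}^2$. The second is controlled by (4.3).

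**Step 5: the recursion.** Define the finite quantities
$$Z_k(t)^2=\max_{|\alpha|=k}\Big(\sup_{[0,t]}\|f_\alpha\|_{\mathcal X}^2+\int_0^t\|f_\alpha\|_{\mathcal Y}^2\Big).$$
Pair (4.2) with $f_\alpha$ in $\mathcal X$. The term $v\cdot\nabla_x$ drops out. Use Steps 1 and 4, Young's inequality, and $\sum_{|\beta|=j}\binom\alpha\beta=\binom kj$. Integrate in time and fix $\varepsilon$ small enough to absorb $C\varepsilon Z_k^2$. We get
$$Z_k(t)^2\le C_1k\int_0^tZ_k^2+C^{2k}(k!)^{2\kappa}+C\Big(\sum_{j=1}^{k-1}\binom kjZ_j(t)Z_{k-j}(t)\Big)^2 .$$
Set $y_k=(k!)^{-\kappa}\sup_te^{-C_1kt}Z_k(t)$. The first term on the right is at most $\frac12e^{2C_1kt}(k!)^{2\kappa}y_k^2$ and can be absorbed. Since $\kappa\ge1$, we obtain
$$y_k\le C^k+C\sum_{j=1}^{k-1}y_jy_{k-j}$$
for some $C\ge1$.

Let $z=1/(8C^2)$ and $S_N=\sum_{k=1}^Ny_kz^k$. Then $S_N\le1/(4C)+CS_{N-1}^2$, so $S_N\le1/(2C)$ by induction. Thus $\|\Gamma^\alpha f\|_{\mathcal X}\le C^{|\alpha|+1}(|\alpha|!)^\kappa$. By (4.1),
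$$t^{(m+1)|\alpha|}\|\partial_{x,v}^\alpha f(t)\|_{\mathcal X}\le C^{|\alpha|+1}(|\alpha|!)^\kappa .$$
Sobolev embedding gives (1.4). ∎

## 5. Tails and weak solutions

**Lemma 5.1.** *Let $\gamma\le0$ and let $f$ be a homogeneous weak solution on $[0,T]$, assumed bounded if $\gamma\le-1$. If $f_0$ has a tail of order $\rho\in[0,2]$, then so does $f$.*

*Proof.* By (F1) all moments are bounded, which settles $\rho=0$. For $\rho>0$ we use partial sums of moments, as in [ACGM].

Put $E=\langle v\rangle^2$, $S=E+E_*$, $\bar E=c_\theta^2E+s_\theta^2E_*$ and $m_k=\int fE^k$. By (2.2), $\operatorname{Av}(E'-\bar E)=0$ and
$$(E'-\bar E)^2\le4c_\theta^2s_\theta^2E_*\min\{E,|v-v_*|^2\}.$$
For $k\ge2$, the quotient $[x^k-\bar E^k-k\bar E^{k-1}(x-\bar E)]/(x-\bar E)^2$ is a polynomial in $x$ with nonnegative coefficients. At $x=S\ge E'$ it is at most $kS^{k-1}/(S-\bar E)\le kS^{k-1}/(c_\theta^2E_*)$. Together with convexity this gives
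$$\operatorname{Av}E'^k-E^k\le s_\theta^2(E_*^k-E^k)+4ks_\theta^2\min\{E,|v-v_*|^2\}S^{k-1}.\tag{5.1}$$
The first term is antisymmetric, so it contributes nothing to $dm_k/dt$. If $\gamma\ge-2$ or $|v-v_*|\ge1$, then $|v-v_*|^\gamma\min\{E,|v-v_*|^2\}\le S$.

Suppose $\gamma<-2$ and $|v-v_*|\le1$. Then $E',\bar E,E_*\le\max\{1.1E,C\}$. By Taylor's formula, the last term of (5.1) can be replaced by $Cs_\theta^2k^2|v-v_*|^2(1.1^kE^k+C^k)$. Now
$$k^2\,1.1^k|v-v_*|^{\gamma+2}E^k\le|v-v_*|^{2\gamma+4}E^k+k^4\,1.21^kE^k .$$
The first term contributes $O(m_k)$, because $f$ is bounded and $2\gamma+4>-3$. The second is $O(S^k)$, because $S\ge4E/3$ in this region.

In all cases,
$$\frac{dm_k}{dt}\le Ck\sum_{j=0}^k\binom kjm_jm_{k-j}+C^k .$$
Let $b_k=(a_0e^{-Kt})^km_k/(k!)^{2/\rho}$ and $M_N=\sum_{k\le N}b_k$. Choose $a_0\in(0,1]$ with $M_\infty(0)<\infty$. Since $2/\rho\ge1$,
$$\frac{dM_N}{dt}\le C+(2CM_N-K)\sum_{k\le N}kb_k .$$
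Take $K=2C(M_\infty(0)+CT+1)$. A continuity argument gives $M_N\le M_\infty(0)+CT$ for all $N$. Hence $m_k\le C^{k+1}(k!)^{2/\rho}$ on $[0,T]$, which is equivalent to a tail of order $\rho$. ∎

*Proof of Theorem 2.* By (F1) and (F2), $f$ is bounded in $\mathcal S$ on every $[\tau,T]$ with $\tau>0$. The operator $Q$ is continuous on $\mathcal S\times\mathcal S$, so the equation shows that $f$ is a regular solution there. For (a), apply Theorem 1 with $\rho=0$. For (b), apply Lemma 5.1 and Theorem 1. These two results also apply directly to regular solutions for all $\gamma<0$ in (1.2). ∎

## 6. Proof of Theorem 3

We first show that a better index for the nonlinear equation would imply a better estimate for the linearized equation. We then disprove that estimate.

### 6.1 Solutions near $\mu$

Let $V$ be the closure of $C_c^\infty$ in the norm $\|\cdot\|_X+\|\cdot\|_Y$, and let $Z=C([0,T];X)\cap L^2(0,T;V)$. We need three properties of $V$.

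- It contains every $h$ with $\langle v\rangle^{\ell+2}h\in H^s$, by Lemma 2.1(c).
- It is stable under $h\mapsto h_\pm$. Indeed these maps do not increase the norm, and they send real $C_c^\infty$ functions to compactly supported Lipschitz functions.
- Translations act on it strongly continuously. Indeed $\|h\|_Y^2\approx\mathcal E_{1_{\mathcal B}}(wh)$ for any fixed ball $\mathcal B$, and $\mathcal E$ is translation covariant. The multiplier $w(\cdot+y)/w$ is bounded and changes by $O(\theta)$ in a collision with $v_*\in\mathcal B$. Continuity follows by density.

By Proposition 3.1 and Lions' theorem for $V\subset X\subset V'$, the problem $\partial_th=\mathcal Lh+F$ has a unique solution in $Z$ for $h(0)\in X$ and $F\in L^2(0,T;V')$. This defines $e^{t\mathcal L}$.

Let $L$ also denote the Friedrichs extension of the operator in (F3). By (F3), multiplication by $\sqrt\mu$ maps its form domain boundedly into $V$. Uniqueness then gives
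$$e^{t\mathcal L}(\sqrt\mu\,g)=\sqrt\mu\,e^{-tL}g\qquad(g\in\mathcal S).\tag{6.1}$$

**Lemma 6.1.** *There is a bounded holomorphic map $\mathsf S$ from a complex ball $\{\|h_0\|_X<\varepsilon_0\}$ to $Z$ such that $f=\mu+\mathsf S(h_0)$ solves the homogeneous equation with datum $\mu+h_0$, and*
$$\mathsf S(h_0)=e^{t\mathcal L}h_0+O(\|h_0\|_X^2).$$
*If $0\le h_0\in\mathcal S$, then $f$ is a regular solution, and $\sup_t\|\partial^\alpha f\|_X$ is bounded in terms of the norms $\|\partial^\beta h_0\|_X$, $|\beta|\le|\alpha|$.*

*Proof.* By (3.1), $Q:Z\times Z\to L^2(0,T;V')$ is bounded. The contraction principle for $\partial_th=\mathcal Lh+Q(h,h)$ gives $\mathsf S$, with uniqueness in a small ball of $Z$. We shrink $\varepsilon_0$ so that all derivatives of $\mathsf S$ are bounded.

Let $h_0\ge0$ and $h=\mathsf S(h_0)$. Since $f_+f_-=0$, we have $(Q(f_+,f_+),f_-)_X\ge0$. Using $f_+-\mu=h+f_-$ and $0\leq f_-\le|h|$, we find
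$$\begin{aligned}\tfrac12\tfrac d{dt}\|f_-\|_X^2&\le(\mathcal Lf_-+Q(h+f_-,f_-)+Q(f_-,h),f_-)_X\\&\le(-c+C\|h\|_X)\|f_-\|_Y^2+C(1+\|h\|_Y^2)\|f_-\|_X^2 .\end{aligned}$$
For small $\varepsilon_0$, Gronwall's lemma gives $f_-=0$.

For small $y$, uniqueness gives $f(\cdot+y)=\mu+\mathsf S(f_0(\cdot+y)-\mu)$. Differentiating in $y$ gives the bounds on $\partial^\alpha f$. So $f$ is a classical solution, and in particular a weak one. By (F1) all its moments are bounded. Interpolation with the derivative bounds shows that it is regular. ∎

### 6.2 Reduction to the linearized equation

Let $\mathcal F$ be the Fréchet space of real smooth functions with finite norms
$$\mathfrak p_N(h)=\max_{|\alpha|\le N}\big\|\langle v\rangle^Ne^{\langle v\rangle^\rho/8}\partial^\alpha h\big\|_{L^\infty}.$$

**Lemma 6.2.** *If Theorem 3 fails, there are $\kappa<\kappa_*$ and $N,c,C>0$ such that*
$$\|1_{|D|\ge K}\,e^{T\mathcal L}h\|\le C\,\mathfrak p_N(h)\,e^{-cK^{1/\kappa}}\qquad(0\le h\in\mathcal F,\ K\ge1).\tag{6.2}$$

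*Proof.* The set $\mathcal C=\{h\in\mathcal F:h\ge0,\ \|h\|_X\le\varepsilon_0/2\}$ is a complete metric space. Choose $\frac12<\kappa_j\uparrow\kappa_*$, so that $\mu\in G^{\kappa_j}$. If the theorem fails, $\mathcal C$ is covered by the closed sets
$$\mathcal C_j=\big\{h\in\mathcal C:\ \|1_{|D|\ge K}\mathsf S(h)(T)\|\le j\exp(-K^{1/\kappa_j}/j)\ \text{ for all }K\ge1\big\}.$$
By Baire's theorem, some $\mathcal C_j$ has a relative interior point $h_1$. We may take $\|h_1\|_X<\varepsilon_0/2$. There are then $N$ and $\eta>0$ such that $z(h_1+h)\in\mathcal C_j$ whenever $0\le h\in\mathcal F$, $\mathfrak p_N(h)\le\eta$ and $1-\eta\le z\le1$.

For such $h$, the function
$$z\mapsto1_{|D|\ge K}\mathsf S(z(h_1+h))(T)$$
is holomorphic in $|z|<2$ and bounded uniformly in $h$ and $K$. On $[1-\eta,1]$ it obeys the bound defining $\mathcal C_j$. By the two-constants theorem it is $O(\exp(-cK^{1/\kappa_j}))$ on $|z|\le\frac12$. Cauchy's inequality gives the same bound for its derivative at $0$, which is $1_{|D|\ge K}e^{T\mathcal L}(h_1+h)$. Subtract the case $h=0$ and rescale. ∎

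If (6.2) holds for one $\rho$, it holds with the same $\kappa$ for all larger $\rho$. When $-s\le\gamma<0$ and $\rho<\gamma+2s$, raise $\rho$ to $\gamma+2s$, which does not change $\kappa_*$. When $\kappa_*=\infty$, raise $\rho$ to a positive value so small that still $\kappa<\kappa_*$. It remains to contradict (6.2) in the next two cases.

### 6.3 The case $\gamma\ge0$, or $\rho>0$ and $\rho\ge\gamma+2s$

Let $1\le R\le K$ and $1/K\le\delta\le1$. Consider the wave packet
$$g=c_0\exp\big(-\delta^{-2}(v_1-R)^2-v_2^2-v_3^2\big)e^{2iKv_1},\qquad\|g\|=1 .$$
The function $U=R^{-\gamma/2}\langle v\rangle^{\gamma/2}g$ satisfies
$$\|U\|\lesssim1,\qquad\|\nabla U\|+\|v\wedge\nabla U\|\lesssim K,\qquad\|v\cdot\nabla U\|\lesssim RK\le K^2 .$$
Lemma 2.1(b) and Hölder's inequality give $|\!|\!|U|\!|\!|^2\lesssim K^{2s}$. By (F3) and Proposition 2.3(b), $\langle Lg,g\rangle\lesssim R^\gamma K^{2s}$.

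Put $h=e^{(R^2-|v|^2)/4}g$ and $\psi=e^{(|v|^2-R^2)/4}g$. By (6.1) and Jensen's inequality for the spectral measure of $L$,
$$\langle e^{T\mathcal L}h,\psi\rangle=\langle e^{-TL}g,g\rangle\ge e^{-CR^\gamma K^{2s}}.\tag{6.3}$$

Both $|h|$ and $|\psi|$ are at most
$$c_0\,e^{R^2\delta^2/4}\exp\big(-\tfrac12[\delta^{-2}(v_1-R)^2+v_2^2+v_3^2]\big).$$
The function $h$ is a linear combination of the nonnegative functions $|h|$, $|h|(1+\cos2Kv_1)$ and $|h|(1+\sin2Kv_1)$. Their norms $\mathfrak p_N$ are at most $CK^Ce^{C(R^\rho+R^2\delta^2)}$. Also $|\hat\psi|$ is a Gaussian centred at $2Ke_1$, of width comparable to $1/\delta$ in $\xi_1$. Hence $\|1_{|D|<K}\psi\|\lesssim e^{-cK^2\delta^2}\|\psi\|$.

Split the left side of (6.3) at frequency $K$ and apply (6.2):
$$e^{-CR^\gamma K^{2s}}\le CK^Ce^{C(R^\rho+R^2\delta^2)}\big(e^{-cK^{1/\kappa}}+e^{-cK^2\delta^2}\big).\tag{6.4}$$

If $\gamma\ge0$, take $R=\delta=1$. Since $1/\kappa>2s$, (6.4) fails as $K\to\infty$.

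If $\gamma<0$, put $\lambda=R^\rho$, $\delta=\sqrt\lambda/R$ and $K=A\lambda^{\kappa_*}$, where $A\geq1$. The condition $\rho\ge\gamma+2s$ gives $K\ge AR$. Thus
$$R^\gamma K^{2s}=A^{2s}\lambda,\qquad R^2\delta^2=\lambda,\qquad K^2\delta^2\ge A^2\lambda,\qquad K^{1/\kappa}/\lambda\to\infty .$$
Since $2s<2$, (6.4) fails if we fix $A$ large and let $R\to\infty$.

### 6.4 The case $\gamma<-s$ and $0<\rho<\gamma+2s$

Here we use positivity. Particles that start at speed $R$ almost never speed up, while a definite fraction of them hardly slow down. This leaves a front too steep for (6.2).

For large $R$ put
$$\lambda=R^\rho,\qquad K=\lambda^{\kappa_*},\qquad k=RK=R^{(\rho-\gamma)/s}.$$
Then $K\le R$ and $k^sR^\gamma=\lambda$. Also $\lambda=o(k)$ and $\lambda=o(R^2)$. Let $h\ge0$ be smooth, of mass one, and supported in $R\le|v|\le R+1/R$, with each derivative bounded by a power of $R$. Then $\mathfrak p_N(h)\le e^{C\lambda}$. Set $u=e^{T\mathcal L}h$ and
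$$\psi(v)=\Psi(|v|^2/R^2),\qquad\Psi(y)=\begin{cases}y^k,&y\le1,\\1+k(y-1),&y\ge1.\end{cases}$$

*Lower bound for $\int u\psi$.* The function $\Psi$ is convex and increasing, and $y\,d\Psi/dy\le k\Psi$. By (2.2) and Jensen's inequality,
$$\operatorname{Av}\psi'\ge\Psi(c_\theta^2|v|^2/R^2)\ge c_\theta^{2k}\psi .$$
Let $f=\mu+\mathsf S(\varepsilon h)$ with $0<\varepsilon\le e^{-\lambda}$. By Lemma 6.1, $0\le f\le C\langle v\rangle^{-\ell}$ uniformly in $\varepsilon$ and large $R$. Since $\int(1-c_\theta^{2k})\,d\nu\lesssim k^s$, and $\psi\le4^{-k}$ on $|v|\le R/2$,
$$\frac d{dt}\int f\psi\ge-Ck^s\int f\psi\langle v\rangle^\gamma\ge-C\lambda\int f\psi-C2^{-k}.$$
Therefore $\int f(T)\psi\ge\varepsilon e^{-C_0\lambda}-C2^{-k}$, with $C_0\ge1$ independent of $\varepsilon$ and $R$.

On the other hand, $f(T)=\mu+\varepsilon u+O(\varepsilon^2R^C)$ in $X$. Moreover $\psi\le k\langle v\rangle^2$ and $\int\mu\psi\le4^{-k}+Cke^{-R^2/16}$. Choosing $\varepsilon=e^{-2C_0\lambda}$, we obtain for large $R$
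$$\int u\psi\ge\tfrac12e^{-C_0\lambda}.\tag{6.5}$$

*Upper bound for $\int u\psi$.* Choose $\eta>0$ with $(1+\eta)\kappa<\kappa_*$. Put
$$M=\lambda^{1+\eta},\qquad K_1=M^\kappa=o(K),\qquad U=1_{|D|<K_1}u .$$
Summing (6.2) over dyadic frequency shells gives
$$\|\nabla u\|_{L^\infty}\le e^{C\lambda},\qquad\|u-U\|_{L^\infty}\le e^{-cM}.$$
Since $e^{-TL}$ is a contraction, (6.1) gives
$$\|e^{(|v|^2-R^2)/4}u\|\le R^C.\tag{6.6}$$
So the $L^2$ norm of $u$ on $|v|\ge r_0:=R+M/R$ is at most $R^Ce^{-M/2}$. By the gradient bound, $|u|+|U|\le e^{-cM}$ on that set, after decreasing $c$.

For $\omega\in\mathbb S^2$, the function $z\mapsto U(z\omega)$ is entire and bounded by $R^Ce^{K_1|\operatorname{Im}z|}$. Consider the disc with centre $r_0$ and radius $d=c_1M/K_1$. In this disc the function is at most $R^Ce^{c_1M}$, and on the radius $[r_0,r_0+d)$ it is at most $e^{-cM}$. For a small fixed $c_1$, the two-constants theorem gives
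$$|U(z\omega)|\le e^{-c'M}\qquad(|z-r_0|\le d/2).$$
Since $M/R+M/K=o(d)$, it follows that $|u|\le e^{-c''M}$ on $|v|\ge R-M/K$.

On $|v|\le R-M/K$ we have $\psi\le e^{-2M}$. On $|v|\ge2R$ we use (6.6). Altogether,
$$\Big|\int u\psi\Big|\le R^C\big(e^{-cM}+e^{-R^2/2}\big).$$
This contradicts (6.5), because $\lambda=o(M)$ and $\lambda=o(R^2)$.

Thus (6.2) is impossible in every case, and Theorem 3 follows from Lemma 6.2. ∎
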